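\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem*{MainThm}{Main Theorem}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\N{\mathbb N}\def\T{\mathbb T}
\def\D{\mathcal D}\def\A{\mathcal A}\def\eps{\varepsilon}\def\f{\varphi}
\def\wt{\widetilde}\def\wh{\widehat}
\DeclareMathOperator{\Len}{Len}
\DeclareMathOperator{\re}{Re}

\title[The effective Hamiltonian of a generic convex billiard]{The effective Hamiltonian determines a generic convex billiard}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35B27, 37J51, 37C83, 35P05, 58J53}
\keywords{homogenization, inverse problems, Aubry--Mather theory, billiards, length spectrum, Laplace spectrum}

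\begin{document}

\begin{abstract}
We study the inverse homogenization problem for the network of chords of a smooth, positively curved plane domain. Its effective Hamiltonian is Mather's $\alpha$--function of the billiard. We prove that a $C^\infty$--generic domain is determined by this function, up to isometries, among all smooth positively curved domains. The same holds for the unmarked length spectrum and for the Dirichlet spectrum: within this class, one can hear the shape of a generic drum. No symmetry, analyticity or closeness to an ellipse is assumed, and the second domain need not be generic or close to the first.
\end{abstract}

\maketitle

\section{Introduction}

Homogenization of Hamilton--Jacobi equations, initiated in \cite{LPV}, replaces an oscillating medium by a single function, the \emph{effective Hamiltonian}. In convex problems this is Mather's $\alpha$--function, the Fenchel transform of the minimal average action $\beta$. Pozza, Siconolfi and Sorrentino \cite{PSS} established this picture on periodic networks. It leads to a basic question: \emph{does the limit equation determine the medium?}

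Over a finite base graph it does not. The discretization in \cite{PSS} retains only certain integrals along each arc, so rearranging the Hamiltonian along an arc has no effect on the limit. The question becomes a classical open problem when the vertices fill the boundary of a convex plane domain $\Omega$, the arcs are its chords, and crossing a chord takes one unit of time and costs minus its length. Minimizing paths are then billiard trajectories, and $-n\beta(p/n)$ is the largest perimeter of an inscribed $n$--gon winding $p$ times. Whether these numbers determine $\Omega$ is the \emph{marked length spectrum problem}, which goes back to Guillemin and Melrose, see \cite{GM2,Siburg,HKS}. It is the dynamical counterpart of Kac's question \cite{Kac} on the eigenvalues of the Laplacian.

We answer both questions positively for generic domains, within the class of smooth domains with positive curvature. The precise statement is in Section \ref{setting}. Some comments may clarify its scope.

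\begin{itemize}
\item \emph{Genericity}: It is meant in the sense of Baire, for the $C^\infty$ topology. We do not exclude exceptional isospectral pairs, and we do not decide whether a given domain is exceptional.
\item \emph{The second domain}: It is an arbitrary smooth domain with positive curvature. Nonconvex domains are not considered.
\item \emph{The data}: Any one of the following suffices: the effective Hamiltonian, the set of lengths of periodic orbits without markings or multiplicities, the Dirichlet eigenvalues.
\end{itemize}

\subsection{Main novelties and strategy}

We use tiny high-frequency ripples of the boundary as \emph{probes} of its overall shape. A ripple of frequency close to $n$ shifts the lengths of the orbits with $n$ reflections. The shift measures the modulus of one Fourier coefficient of the ripple, computed in the coordinate which makes the reflection points equidistant. This coordinate is a corrector, and it changes slightly with the winding number. By comparing three winding numbers we read off the first term of the corrector, and then the curvature.

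Three facts make this work against an unknown second domain.
\begin{itemize}
\item \emph{Transfer of regularity}: The asymptotic expansion of the lengths controls all Sobolev norms of the curvature. So the second domain is as smooth as the first, quantitatively, and its high frequencies can be treated linearly.
\item \emph{Transfer of probes}: The second domain is forced to carry a ripple with the same Fourier moduli as the first. Only the phases remain unknown.
\item \emph{Redundancy}: We insert the same probe at many frequencies. By a quantitative Sard theorem, accidental coincidences of lengths cannot spoil all of them. This removes the need for a marking.
\end{itemize}

\subsection{Comparison with previous literature}

Inverse homogenization problems on tori are studied in \cite{LTY,TY,JTY}, and rigidity properties of $\beta$ in \cite{MS,FLS}. For billiards, the Taylor coefficients of $\beta$ at $0$ are equivalent to the Marvizi--Melrose invariants \cite{MM,Sor}. They do not determine the domain \cite{BK}, but they give compactness of isospectral classes \cite{Vig}. Huang, Kaloshin and Sorrentino \cite{HKS} recovered from $\beta$, for a generic domain, the Lyapunov exponents of the maximizing periodic orbits. De Simoi, Kaloshin and Wei \cite{DKW} excluded nontrivial length-isospectral deformations among axially symmetric domains close to a disc.

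For the Laplacian there are isospectral nonconvex polygons \cite{GWW}. Zelditch \cite{Z} proved spectral determination within a generic class of analytic domains with a symmetry. Hezari and Zelditch \cite{HZ} proved it for ellipses of small eccentricity, among all smooth domains. As far as we know, determination of a generic smooth convex domain was open for each of the three kinds of data.

We use Lazutkin's coordinate \cite{Laz} and the generating function of Bialy and Mironov \cite{BM}. The link between orbits with $n$ reflections and the $n$th Fourier mode in Lazutkin's coordinate is central in \cite{DKW}. The expansion in Section \ref{correctors} is a version of that in \cite{MM}, and Proposition \ref{coercive} is a version of the estimate behind \cite{Vig}. We prove both because we need uniform statements. Recovering Fourier phases from triple products, as in Section \ref{epi}, is the classical bispectrum method of signal processing.

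\subsection{Organization of the article}

Section \ref{setting} contains the setting and the Main Theorem. Sections \ref{action} and \ref{correctors} describe the orbits with many reflections. Section \ref{resonances} computes the effect of high frequencies on their lengths, and Section \ref{probes} contains the category argument. The domain is reconstructed in Section \ref{epi}. Three technical proofs are postponed to Section \ref{proofs}.

\section*{Some notations and terminology}

\begin{itemize}
\item $\T=\R/2\pi\Z$, and $\wh g(m)=\frac1{2\pi}\int_\T g(x)e^{-imx}dx$. We identify $\R^2$ with $\mathbb C$.
\item A tilde marks the objects attached to the second domain.
\item A \emph{differential polynomial of order at most $k$} in a positive function $\rho$ is a finite sum of monomials $c\rho^b\rho^{(j_1)}\cdots\rho^{(j_l)}$ with $b,c\in\R$ and $\sum j_i\le k$. If $\rho$ and $1/\rho$ are bounded, interpolation gives for such a polynomial $\Pi$
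\begin{equation}\label{tame}\tag{T}
\|\Pi(\rho)\|_{C^m}\le C(1+\|\rho\|_{C^{k+m}}).
\end{equation}
\end{itemize}

\section{Convex billiards and main theorem}\label{setting}

\subsection{Domains and orbits}

A domain is described by its support function. We set
\[
\D:=\{h\in C^\infty(\T)\mid \rho:=h+h''>0\},\qquad
\D_M:=\{h\in\D\mid \rho\ge1/M,\ \|\rho\|_{C^{100}}\le M\}.
\]
The set $\D$ is open in $C^\infty(\T)$, hence a Baire space. The boundary of the domain is $\gamma(\f)=(h+ih')e^{i\f}$. We have $\gamma'=i\rho e^{i\f}$, so $\rho$ is the radius of curvature and $L=\int_\T\rho$ is the perimeter. The function $\rho$ determines the domain up to translations.

A \emph{$(p,n)$--orbit} is a billiard trajectory with reflection points $\gamma(\psi_j)$, where $0<\psi_{j+1}-\psi_j<2\pi$ and $\psi_{j+n}=\psi_j+2\pi p$. The total length of $n$ consecutive chords is a \emph{$(p,n)$--length}. The set of all such lengths is the \emph{length spectrum} $\Len(h)$. For coprime $p,n$ with $0<p/n\le1/2$ there is a largest $(p,n)$--length $T_{p,n}$, and
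\[
\beta(p/n)=-T_{p,n}/n,
\]
see \cite{Siburg}. The effective Hamiltonian $\alpha$ is the Fenchel transform of the convex function $\beta$, so each determines the other.

\begin{MainThm}
There is a residual set $\mathcal G\subset\D$ with the following property. Let $h\in\mathcal G$ and $\wt h\in\D$, and assume that the two domains have
\begin{itemize}
\item[\bf(a)] the same effective Hamiltonian, or
\item[\bf(b)] the same length spectrum, or
\item[\bf(c)] the same Dirichlet eigenvalues, counted with multiplicity.
\end{itemize}
Then they are congruent.
\end{MainThm}

\subsection{Lazutkin's coordinate and echoes}

We put
\[
I_0:=\int_\T\rho^{1/3},\qquad X(\f):=\frac{2\pi}{I_0}\int_0^\f\rho^{1/3},\qquad u:=X^{-1},\qquad\mu:=\dot u .
\]
Dots denote derivatives in $x=X(\f)$. The function $\mu$ is positive with mean $1$, and $\rho\circ u=(I_0/2\pi)^3\mu^{-3}$. Hence $I_0$ and $\mu$ determine $\rho$. Rotating the domain translates $\mu$ by an arbitrary amount, and a reflection changes it into $\mu(-x)$.

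We define $\eta$, with zero mean, and $a$ by
\begin{equation}\label{etaa}
\dot\eta=\frac1{15}\Big(\frac{\ddot\mu}\mu+\frac{\mu^2}8\Big)+\text{const},\qquad
a=-\frac{\ddot\mu}{12\mu}-\frac{\mu^2}{24}.
\end{equation}
These are the two functions which the probes detect. Note that
\begin{equation}\label{mu2}
a+\tfrac54\dot\eta=-\tfrac1{32}\mu^2+\text{const}.
\end{equation}

\begin{Definition}
We say that $\wt h$ \emph{echoes} $h$ if $\wt L=L$, $\wt I_0=I_0$, and every $T_{p,n}(h)$ belongs to $\Len(\wt h)\cup L\N$.
\end{Definition}

All three cases of the Main Theorem will follow from:

\begin{Theorem}\label{echo}
For $h$ in a residual subset of $\D$, every $\wt h\in\D$ which echoes $h$ is congruent to it.
\end{Theorem}

\section{The discrete action functional}\label{action}

A \emph{$(p,n)$--configuration} is an increasing sequence $\f=(\f_j)$ with $\f_{j+n}=\f_j+2\pi p$. We write $\psi_j=(\f_j+\f_{j+1})/2$ and $\delta_j=(\f_{j+1}-\f_j)/2$. Its \emph{action} is
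\begin{equation}\label{act}
\A_\rho(\f):=\sum_{j=0}^{n-1}\int_{\psi_{j-1}}^{\psi_j}\rho(t)\cos(t-\f_j)\,dt=\sum_{j=0}^{n-1}2h(\psi_j)\sin\delta_j ,
\end{equation}
where the equality is an integration by parts. It is linear in $\rho$. We also have $\A_\rho=pL-\sum_jD(\f_j,\f_{j+1})$, with
\[
D(\f,\f'):=\int_0^{(\f'-\f)/2}\big(\rho(\f+t)+\rho(\f'-t)\big)(1-\cos t)\,dt=-D(\f',\f),
\]
and
\[
E_j:=\frac{\partial\A_\rho}{\partial\f_j}=\int_{-\delta_{j-1}}^{\delta_j}\rho(\f_j+t)\sin t\,dt .
\]

Given a $(p,n)$--orbit, let $ie^{i\f_j}$, with $\f_j\in(\psi_{j-1},\psi_j)$, be the direction of the chord ending at $\gamma(\psi_j)$. The reflection law says that $\psi_j$ is the midpoint of $\f_j$ and $\f_{j+1}$, and $\delta_j\in(0,\pi)$ is the angle of reflection. Since $\gamma'=i\rho e^{i\f}$, all the $E_j$ vanish and $\A_\rho(\f)$ is the length of the orbit.

If $\delta=\delta_{j-1}$ is small, the equation $E_j=0$ determines $\delta_j\in(0,\pi)$ as a smooth function of $(\f_j,\delta)$, namely $\delta_j=\delta-\frac{2\rho'}{3\rho}(\f_j)\delta^2+O(\delta^3)$. The quadratic term cancels in the variables $x_j=X(\f_j)$ and $y_j=x_{j+1}-x_j$:
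\begin{equation}\label{rec}
y_j=y_{j-1}+y_{j-1}^3\,g(x_j,y_{j-1}),
\end{equation}
where $g$ is bounded in $C^1$ uniformly on $\D_M$.

\begin{Lemma}\label{graze}
Given $M,P$, there is $C$ such that the following holds for $h\in\D_M$ and $n\ge C$. All angles of a $(p,n)$--orbit with $p\le P$ lie in $[1/(Cn),C/n]$. An orbit with $n$ reflections and length at most $PL$ is, for one of its orientations, a $(p,n)$--orbit with $p\le C$.
\end{Lemma}
\begin{proof}
In both cases some $\delta_j$ is $O(1/n)$, because $\sum\delta_j=\pi p$ or because some chord has length $O(1/n)$. By \eqref{rec}, $y_{j+i}=y_j(1+O(1/n))$ for $0\le i\le n$. The sum of $n$ consecutive $y_i$ is $2\pi p$, which gives both claims.
\end{proof}

A family of approximate orbits gives the lengths of all true orbits, with a quadratic error.

\begin{Lemma}\label{compare}
Let $h\in\D_M$ and $p\le P$. Let $(\f^x)_{x\in\R}$ be a $C^1$ family of $(p,n)$--configurations with increments comparable to $1/n$, with $\partial_x\f_j^x=O(1)$, and with $x\mapsto\f_0^x$ onto $\R$. Assume that
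\[
|E_j(\f^x)|+|\partial_xE_j(\f^x)|\le e\le n^{-10}\qquad\text{for all }j,x .
\]
If $n$ is large, then for every $(p,n)$--length $\ell$ there is $x$ with
\[
|\ell-\A_\rho(\f^x)|+|\partial_x\A_\rho(\f^x)|\le Cn^7e^2 .
\]
\end{Lemma}
\begin{proof}
Let $\f$ be the orbit, and choose $x$ with $\f_0^x=\f_0$. Since $\partial E_j/\partial\delta_j$ is of order $1/n$, the configuration $\f^x$ satisfies \eqref{rec} with an error $O(ne)$. So $v_j=X(\f_j^x)-X(\f_j)$ satisfies $v_0=v_n=0$ and
\[
|v_{j+1}-2v_j+v_{j-1}|\le C\big(n^{-3}|v_j|+n^{-2}|v_j-v_{j-1}|+ne\big).
\]
If $V$ is the maximum of the left side, then $|v_j-v_{j-1}|\le nV$ and $|v_j|\le n^2V$. Thus $V\le CV/n+Cne$, and $|\f_j^x-\f_j|\le Cn^3e$.

Since $\f$ is critical, $\A_\rho(\f^x)-\ell=O(n\cdot n^6e^2)$. Next expand $0=\nabla\A_\rho(\f)$ at $\f^x$ and pair it with $\partial_x\f^x$. By the symmetry of the Hessian,
\[
\partial_x\A_\rho(\f^x)=\sum_j\partial_xE_j(\f^x)\,(\f_j^x-\f_j)+O(n^7e^2)=O(n^7e^2).\qedhere
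\]
\end{proof}

\section{Correctors and asymptotic invariants}\label{correctors}

\subsection{The formal cell problem}

For a small positive function $z$ on $\T$, let $\Phi^\sigma$ be the flow of $z(\f)\partial_\f$. Set
\[
\mathbf N(z):=\int_\T\frac{d\f}z,\qquad
\mathbf D(z):=\int_\T D(\Phi^{-1/2}\f,\Phi^{1/2}\f)\frac{d\f}z,\qquad
\mathbf H(z):=z^2\frac{\delta\mathbf D}{\delta z}.
\]
Let $E_z(\f)$ be the value of $E_0$ on the sequence $(\Phi^j\f)_j$. We claim that
\begin{equation}\label{noether}
E_z=\partial_\f\mathbf H(z).
\end{equation}
Indeed $\mathbf D=\int_0^{\mathbf N}D(Y(\sigma-\frac12),Y(\sigma+\frac12))\,d\sigma$, where $Y$ is a flow line. Vary the inverse of $Y$ by a periodic function $\zeta(\f)$. Then $\delta Y=-z\zeta$ and $\delta z=-z^2\zeta'$. The first identity gives $\delta\mathbf D=\int E_z\zeta\,d\f$, and the second gives $\delta\mathbf D=-\int\mathbf H\zeta'\,d\f$. This proves \eqref{noether}.

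Replace $z$ by $\eps z$ and expand in $\eps$. The function $D$ is antisymmetric and $D(\f,\f+t)=\rho t^3/24+O(t^4)$. Hence, formally,
\[
\mathbf D=\sum_{k\ge0}\int_\T\Lambda_k,\quad \Lambda_0=\frac{\rho z^2}{24},\qquad
\mathbf H=\sum_{k\ge0}\mathbf H_k,\quad\mathbf H_0=\frac{\rho z^3}{12}.
\]
Here $\Lambda_k$ and $\mathbf H_k$ are polynomials in $\rho,z$ and their derivatives, of total order at most $2k$. They are linear in $\rho$, and homogeneous in $z$ of degrees $2k+2$ and $2k+3$.

The equation $\mathbf H(z)=\eps^3/12$ is therefore solved recursively by a formal series
\[
z=\sum_{k\ge0}\eps^{2k+1}z_k,\qquad z_0=\rho^{-1/3},
\]
where $z_k$ is a differential polynomial in $\rho$ of order at most $2k$. By \eqref{noether}, $E_z=0$ formally. We define $I_k=I_k(\rho)$ by the first of the identities
\begin{equation}\label{Ik}
\mathbf N=\sum_{k\ge0}I_k\eps^{2k-1},\qquad
\mathbf D=\sum_{k\ge0}d_kI_k\eps^{2k+2},\qquad d_k:=\frac{1-2k}{24(k+1)} .
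\end{equation}
The second follows from $d\mathbf D/d\eps=-\frac{\eps^3}{12}\,d\mathbf N/d\eps$. Each $I_k$ is the integral of a differential polynomial of order at most $2k$, homogeneous of degree $(1-2k)/3$ in $\rho$.

\begin{Proposition}\label{approx}
Fix $r,M,P$. Assume $N\ge1$, $\rho\ge1/M$, and $\|\rho\|_{C^k}\le MN^k$ for $k\le4r+10$. If $p\le P$ and $N/n$ is small, there is $\eps$, comparable to $1/n$, such that $z=\sum_{k<r}\eps^{2k+1}z_k$ has $\mathbf N(z)=n/p$. Put $\omega=2\pi p/n$ and let $\omega U'=z(U)$. Then $\f_j^x=U(x+(j-\frac12)\omega)$ are $(p,n)$--configurations and, with $e=(N/n)^{2r}$,
\begin{gather*}
|E_j(\f^x)|+|\partial_xE_j(\f^x)|\le CNe,\qquad
\frac{n\eps}p=\sum_{k<r}I_k\eps^{2k}+O(e),\\
\A_\rho(\f^x)=p\Big(L-\sum_{k<r}d_kI_k\eps^{2k+2}\Big)+O(ne).
\end{gather*}
\end{Proposition}
\begin{proof}
In the variable $N\f$ the vector field is $\sum_{k<r}(\eps N)^{2k+1}N^{-2k}z_k$, and the coefficients $N^{-2k}z_k$ have bounded derivatives. So $E_z$, $\eps/z$ and the integrand of $\mathbf D$ have bounded derivatives, up to the orders needed, as functions of $(N\f,\eps N)$. Their Taylor expansions in $\eps N$ agree with the formal ones below order $2r$. This gives the estimate on $E_j$, and the expansions of $\eps\mathbf N$ and $\mathbf D$ with remainder $O((\eps N)^{2r})$. The intermediate value theorem gives $\eps$.

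Since $U(x+2\pi)=U(x)+2\pi$, the $\f^x$ are $(p,n)$--configurations. The mean of $\A_\rho(\f^x)$ over $x\in\T$ is $pL-n\mathbf D/\mathbf N=p(L-\mathbf D)$. Its derivative is $O(ne)$, because $E_z=O(e)$.
\end{proof}

\begin{Corollary}\label{expansion}
Uniformly for $h\in\D_M$ and $p\le P$, every $(p,n)$--length satisfies
\begin{equation}\label{two}
\ell=pL-\frac{p^3I_0^3}{24n^2}+O(n^{-4}).
\end{equation}
If two domains have a common $(1,n)$--length for infinitely many $n$, they have the same $L$ and the same $I_k$ for all $k$.
\end{Corollary}
\begin{proof}
Apply Proposition \ref{approx} with $N=1$, and Lemma \ref{compare}. The choice $r=10$ gives \eqref{two}. With $r$ arbitrary and $\eps$ eliminated, the $(1,n)$--lengths have an asymptotic expansion $L-\sum b_kn^{-2k-2}$. Here $b_0=I_0^3/24$, and for $k\ge1$ the coefficient $b_k$ equals $I_0^{2k+2}I_k/(8k+8)$ plus a function of $I_0,\dots,I_{k-1}$.
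\end{proof}

\begin{Proposition}\label{coercive}
For $k\ge2$ there is $C=C(k,M)$ such that on $\D_M$
\[
C^{-1}\|\rho\|_{H^k}^2-C\le|I_k|\le C\|\rho\|_{H^k}^2+C .
\]
\end{Proposition}

The proof is in Section \ref{pcoercive}.

\subsection{Recovering the marking}

Given $M,P$, choose $n_0=n_0(M,P)$ as follows, by Lemma \ref{graze} and \eqref{two}. For $h\in\D_M$, an orbit of length at most $PL$ with $n>n_0$ reflections is, up to orientation, a $(p,n)$--orbit with $p\le P$. Moreover the error in \eqref{two} is less than half the preceding term, which in turn is less than $L/10$.

Let $\Sigma(h)$ be the set of critical values of the functions $\sum_j2h(\psi_j)\sin\delta_j$, for $0<p<n\le n_0$, on the sets $\{0\le\f_0\le2\pi,\ 0\le\delta_j\le\pi\}$. It is compact and contains the lengths of all orbits with at most $n_0$ reflections.

Yomdin's theorem \cite{Y} says that the critical values of a $C^s$ function on a cube of $\R^d$ can be covered by $Ct^{-d/s}$ intervals of length $t\le1$. The constant depends only on $d$, $s$, the cube and the $C^s$ norm. Consequently:
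\begin{equation}\label{sard}
\Sigma(h)\text{ is covered by }CY^{4n_0/s}\text{ intervals of length }Y^{-4}\qquad(Y\ge1),
\end{equation}
where $C$ depends only on $n_0$, $s$ and a bound for $\|\rho\|_{C^s}$.

\begin{Lemma}\label{marking}
Let $h,\wt h\in\D_M$, with $\wt h$ echoing $h$. Call $n$ \emph{exceptional} if, for some $p\le P$ coprime to $n$, the domains have no common $(p,n)$--length. For every $s$ there are at most $CY^{4n_0/s}$ exceptional $n\le Y$, where $C$ depends only on $M,P,s$ and a bound for $\|\wt\rho\|_{C^s}$. In particular $\wt I_k=I_k$ for all $k$.
\end{Lemma}
\begin{proof}
Fix $p$. By \eqref{two} the numbers $T_{p,n}(h)$, for large $n\le Y$, are $cY^{-3}$--separated and are not in $L\N$. By \eqref{sard} at most $CY^{4n_0/s}$ of them lie in $\Sigma(\wt h)$. Any other one is a $(p',n')$--length of $\wt h$ with $n'>n_0$. Then \eqref{two} gives $p'=p$ and $n'=n+O(1/n)$, so $n'=n$. The last claim follows from Corollary \ref{expansion}, taking $s>4n_0$.
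\end{proof}

\section{High frequencies and resonances}\label{resonances}

Fix $M$, $P$ and an integer $s\ge1000$. We consider domains $h=h_q\in\D_M$, depending on a parameter $q\to\infty$, such that
\begin{equation}\label{profile}
\|\rho\|_{C^k}\le C_k\,q^{(k-s)_+}\qquad\text{for all }k .
\end{equation}
A quantity is \emph{negligible} if it is $O(q^{-6s/5})$. We set $N=q^{3/4}$ and $R=q^{1/2}$.

Split $h=h_\flat+h_\sharp$ by $\wh h_\flat(m)=\chi(m/N)\wh h(m)$, where $\chi\in C_c^\infty(\R)$ is even and equals $1$ on $[-1,1]$. Then $\|\rho_\flat\|_{C^k}\le C\|\rho\|_{C^k}$ and $\|\rho_\flat\|_{C^k}\le C_kN^{(k-s)_+}$ for all $k$. For $k\le s$,
\begin{equation}\label{sharp}
\|h_\sharp\|_{C^k}+\|\rho_\sharp\|_{C^k}\le CN^{k-s},\qquad
\Big|\int h_\sharp g\Big|+\Big|\int\rho_\sharp g\Big|\le CN^{-s-k}\|g\|_{C^k}.
\end{equation}
Objects attached to $h_\flat$ carry the subscript $\flat$. The \emph{ripple} of $h$ is
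\[
f:=(h_\sharp\circ u_\flat)\,\mu_\flat,\qquad\text{and we put}\qquad f^*(m):=\max_{|m'-m|\le R}|\wh f(m')| .
\]

Let $p\le P$ and $q/2\le n\le q^{1.1}$. Apply Proposition \ref{approx} to $\rho_\flat$ with $r=4s$, so that $e=O(q^{-2s})$. Choose $U$ so that $X_\flat\circ U-\mathrm{id}$ has zero mean, and set
\begin{gather*}
\Psi(x):=\frac{U(x+\frac\omega2)+U(x-\frac\omega2)}2,\qquad
\Delta(x):=\frac{U(x+\frac\omega2)-U(x-\frac\omega2)}2,\\
G:=\frac2\omega\,h_\sharp(\Psi)\sin\Delta,\qquad A_{p,n}(m):=\wh G(m),\qquad
B_{p,n}:=p\Big(L-\sum_{k<r}d_kI_k(\rho_\flat)\eps^{2k+2}\Big).
\end{gather*}

\begin{Lemma}\label{second}
In $C^{s-20}$ we have
\[
X_\flat\circ\Psi=\mathrm{id}+\omega^2\eta_\flat+O(\omega^4),\qquad
\frac{2\sin\Delta}{\omega\Psi'}=1+\omega^2a_\flat+O(\omega^4).
\]
\end{Lemma}

The proof is in Section \ref{psecond}. We now relate the amplitudes $A_{p,n}$ to the ripple, and then to the lengths.

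\begin{Proposition}\label{amplitude}
For $q$ large the following holds.
\begin{itemize}
\item[\bf(i)] $|A_{p,n}(m)|+|\wh f(m)|\le C_k(q/m)^k$ for all $m,k\ge1$.
\item[\bf(ii)] For $n\le m\le q^{1.1}$, up to a negligible term,
\[
|A_{p,n}(m)-\wh f(m)|\le C\,m\,n^{-2}f^*(m),
\]
where $C$ depends only on $M$ and $p$.
\item[\bf(iii)] For $n\le2q$, up to a negligible term, $A_{p,n}(n)=\wh{fw}(n)+O(q^{-3})f^*(n)$, where
\[
w=1+\omega^2(in\eta_\flat+a_\flat)-\tfrac12n^2\omega^4\eta_\flat^2 .
\]
\end{itemize}
\end{Proposition}
\begin{proof}
The $k$th derivatives of $G$ and $f$ are $O(q^k)$, which gives (i). The change of variable $y=X_\flat(\Psi(x))$ gives $A_{p,n}(m)=\wh{fw_m}(m)$, with
\[
w_m(y)=\frac{2\sin\Delta(x)}{\omega\Psi'(x)}\,e^{im(y-x)}
=\big(1+\omega^2a_\flat+O(\omega^4)\big)\,e^{im(\omega^2\eta_\flat+O(\omega^4))}.
\]
The expansion holds in $C^{s-20}$, and $m\omega^2\to0$. So the $\ell^1$ norm of $\wh{w_m-1}$ is at most $Cmn^{-2}$, where for large $q$ the constant depends only on $p$ and $\|\eta_\flat\|_{C^2}$. The frequencies of $w_m$ larger than $R$ contribute $O(R^{21-s}N^{-s})$ to $\wh{fw_m}$, which is negligible. This proves (ii). Item (iii) follows in the same way from $w_n-w=O(q^{-3})$.
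\end{proof}

\begin{Proposition}\label{lengths}
Let $h,\wt h\in\D_M$ satisfy \eqref{profile} and have the same $L$ and $I_k$. If $p$ and $n$ are coprime and the domains have a common $(p,n)$--length, then, up to a negligible term,
\begin{equation}\label{key}
\Big||A_{p,n}(n)|-|\wt A_{p,n}(n)|\Big|\le\sum_{k\ge2}k\big(|A_{p,n}(kn)|+|\wt A_{p,n}(kn)|\big).
\end{equation}
\end{Proposition}
\begin{proof}
Let $\f^x$ be the configurations built from $\rho_\flat$. By \eqref{act} and coprimality,
\[
\A_{\rho_\sharp}(\f^x)=\omega\sum_{j=0}^{n-1}G(x+j\omega)=2\pi p\big(A_{p,n}(0)+g(nx)\big),\qquad
g(\theta):=\sum_{k\ne0}A_{p,n}(kn)e^{ik\theta}.
\]
The term $A_{p,n}(0)$ is the integral of $h_\sharp$ against a function bounded in $C^{s-20}$. It is negligible by \eqref{sharp}. The function $\A_{\rho_\flat}(\f^x)-B_{p,n}$ and its derivative are negligible by Proposition \ref{approx}.

For the full radius $\rho$, the family $\f^x$ satisfies the hypothesis of Lemma \ref{compare} with $e=CN^{1-s}$, and $n^7e^2$ is negligible. So for the common length $\ell$ there is $\theta$ such that $\ell-B_{p,n}-2\pi p\,g(\theta)$ and $g'(\theta)$ are negligible. Now
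\[
g-ig'=2A_{p,n}(n)e^{i\theta}+\sum_{|k|\ge2}(1+k)A_{p,n}(kn)e^{ik\theta}.
\]
Therefore, up to a negligible term,
\[
\Big|\frac{|\ell-B_{p,n}|}{4\pi p}-|A_{p,n}(n)|\Big|\le\sum_{k\ge2}k|A_{p,n}(kn)| .
\]
The same holds for $\wt h$. It remains to show that $B_{p,n}-\wt B_{p,n}$ is negligible.

The variational derivative of $I_k$ is a differential polynomial of order at most $2k$. Integrate it along the segment from $\rho_\flat$ to $\rho$. By \eqref{tame}, \eqref{profile} and \eqref{sharp},
\[
|I_k(\rho)-I_k(\rho_\flat)|\le CN^{-2s}(1+\|\rho\|_{C^{2k+s}})\le CN^{-2s}q^{2k}.
\]
Since $\eps=O(1/q)$, we obtain up to negligible terms
\[
\frac{n\eps}p=\sum_{k<r}I_k(\rho)\eps^{2k},\qquad
B_{p,n}=p\Big(L-\sum_{k<r}d_kI_k(\rho)\eps^{2k+2}\Big).
\]
The two polynomials on the right are the same for $h$ and $\wt h$. They are uniformly Lipschitz on $[0,C/q]$, because $|I_k|\le Cq^{2k-2}$ for $k\ge1$ by \eqref{tame}. Hence $\eps-\wt\eps$ is negligible, and so is $B_{p,n}-\wt B_{p,n}$.
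\end{proof}

\section{Probes}\label{probes}

For $h\in\D$ and a complex trigonometric polynomial $F$, we set
\begin{gather*}
J_m(h,F):=\re\Big(\overline{\wh F(m)}\;\wh{i\eta F}(m)\Big),\qquad
S(h,F):=\frac1{2\pi}\int_\T a|F|^2,\\
K_m(h,F):=|\wh{\eta F}(m)|^2-\re\Big(\overline{\wh F(m)}\;\wh{\eta^2F}(m)\Big).
\end{gather*}
Since $\eta$ is real, Parseval's identity gives
\begin{equation}\label{flux}
\sum_{m\in\Z}J_m(h,F)=0 .
\end{equation}

\begin{Definition}
Let $\tau\ge0$. We say that $\wt h$ \emph{$(F,\tau)$--matches} $h$ if there is a trigonometric polynomial $\wt F$, whose coefficients have the same moduli as those of $F$, with the following property. The values of $S$, and of $J_m$ and $K_m$ for $\tau|m|\le1$, at $(h,F)$ and at $(\wt h,\wt F)$ differ by at most $\tau$.
\end{Definition}

The next result is the core of the paper.

\begin{Theorem}\label{match}
For $h$ in a residual subset of $\D$, every $\wt h$ which echoes $h$ also $(F,0)$--matches it, for every $F$.
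\end{Theorem}
\begin{proof}
Fix $M$, $F$ and $\tau>0$. Let $\mathcal B$ be the set of $h\in\D_M$ which are echoed, but not $(F,\tau)$--matched, by some $\wt h\in\D_M$. We prove that $\mathcal B$ is nowhere dense.

This suffices. Remove these sets for $M,1/\tau\in\N$ and for $F$ with coefficients in $\mathbb Q+i\mathbb Q$. Since the polynomials $\wt F$ range in bounded finite-dimensional sets, we can then let $\tau\to0$ and approximate any $F$.

Assume by contradiction that $\mathcal B$ is dense in a nonempty open set $\mathcal U$, and fix $h_0\in\mathcal U$. We write $C_0$ for constants which, for large $q$, depend only on $M$ and $F$. We choose, in this order:
\begin{itemize}
\item[--] an integer $W\ge2\deg F+1/\tau$, large in terms of $M,F,\tau$, see Step 4;
\item[--] two primes $2W+1<p_1<p_2=:P$;
\item[--] an integer $s\ge1000+44\,n_0(M,P)$ such that $\mathcal U$ contains a $C^s$--neighbourhood of $h_0$ in $\D$.
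\end{itemize}

\smallskip\noindent\textbf{Step 1.} \emph{Inserting the probes.}
For a large integer $q$, let $Q$ be a set of $\lfloor q^{0.3}\rfloor$ integers in $[q,q+2q^{0.9}]$, at mutual distance at least $q^{0.6}$, and all congruent to $W+1$ modulo $p_1p_2$. Let $\kappa=q^{-s-4}$, and let $X_0$ be the Lazutkin coordinate of $h_0$. The function
\[
h_0+2\kappa\,X_0'\sum_{n\in Q}\re\big(F(X_0)e^{inX_0}\big)
\]
lies in $\mathcal U$. Choose $h\in\mathcal B$ within $e^{-q}$ of it in $C^q$, and a corresponding $\wt h\in\D_M$.

We have $\|\rho\|_{C^{k+1}}\le C_kq^{(k-s)_+}$. By Lemma \ref{marking} and Proposition \ref{coercive}, both $h$ and $\wt h$ satisfy \eqref{profile}. By nonstationary phase, $h_\flat-h_0$ is $O(q^{-\infty})$ in every $C^k$. Hence, in the same sense,
\begin{equation}\label{ripple}
f=2\kappa\sum_{n\in Q}\re\big(Fe^{inx}\big)+O(q^{-\infty}).
\end{equation}
By Proposition \ref{amplitude}, $A_{p,n}(kn)$ is negligible when $kn\ge3q/2$.

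By Lemma \ref{marking} there are $O(q^{0.1})$ exceptional $n\le q^{1.1}$. For each of them and each $k\le2q^{0.1}$, at most one element of $Q$ is within $q^{0.55}$ of $n/k$. So there is $n_*\in Q$ such that
\begin{equation}\label{safe}
\text{no $n\le q^{1.1}$ with $|n-kn_*|\le kq^{0.55}$ for some $k\ge1$ is exceptional.}
\end{equation}

\smallskip\noindent\textbf{Step 2.} \emph{The second domain has no harmonics of $n_*$.}
Write $c(n)$ for the $n$th Fourier coefficient of $\wt f$, and put
\[
Z_i:=\{n\mid |n-kn_*|\le ikR\text{ for some }k\ge2\},\qquad Y_i:=\sup_{n\in Z_i}(n/q)^5|c(n)| .
\]
By Proposition \ref{amplitude}(i), the $Y_i$ are bounded and the indices $n>q^{1.1}$ contribute $O(q^{-\infty})$. Let $i\le q^{0.05}$, $n\in Z_i$ and $n\le q^{1.1}$. By \eqref{safe} we may use \eqref{key} with $p=1$. Together with Proposition \ref{amplitude}(i),(ii), it gives
\[
|c(n)|\le o(1)\wt f^*(n)+2\sum_{k\ge2}k\,\wt f^*(kn)+O(q^{1-6s/5}).
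\]
All frequencies on the right lie in $Z_{i+1}$, and $2\sum_{k\ge2}k^{-4}<1/4$. Therefore $Y_i\le\frac12Y_{i+1}+O(q^{2-6s/5})$. Iterating, $Y_i=O(q^{2-6s/5})=O(\kappa q^{-3})$ for $i\le q^{0.04}$.

Returning to \eqref{key}, we conclude that
\begin{equation}\label{equal}
|\wt A_{p,n}(n)|=|A_{p,n}(n)|+O(\kappa q^{-3})
\end{equation}
whenever $|n-n_*|\le q^{0.53}$ and $p\le P$ is coprime to $n$.

\smallskip\noindent\textbf{Step 3.} \emph{The second domain carries a probe.}
Take $p=1$ in \eqref{equal}. By \eqref{ripple} and Proposition \ref{amplitude}(ii),
\[
\Big||c(n)|-\kappa|\wh F(n-n_*)|\Big|\le\frac{C_0}q\big(\kappa+\wt f^*(n)\big)\qquad\text{for }|n-n_*|\le q^{0.53}.
\]
Start from $c=O(1)$ and iterate $s+5$ times. This gives $|c(n)|\le C_0\kappa$ for $|n-n_*|\le3R$. Define
\[
F_q:=\frac1\kappa\sum_{|m|\le2R}\wh f(n_*+m)e^{imx},\qquad
\wt F_q:=\frac1\kappa\sum_{|m|\le2R}c(n_*+m)e^{imx}.
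\]
One more use of the inequality yields a polynomial $\wt F$, depending on $q$, with the same Fourier moduli as $F$ and such that
\begin{equation}\label{close}
\text{all coefficients of $F_q-F$ and $\wt F_q-\wt F$ have modulus at most $C_0/q$.}
\end{equation}

\smallskip\noindent\textbf{Step 4.} \emph{Comparing three winding numbers.}
Let $|m|\le W$ and $n=n_*+m$. Then $n$ is coprime to $p_1$ and $p_2$. Put $t=(2\pi p)^2=n^2\omega^2$. By Proposition \ref{amplitude}(iii),
\[
\kappa^{-2}|A_{p,n}(n)|^2=|\wh F_q(m)|^2+\frac{2t}n\Big(J_m+\frac{S_m}n\Big)+\frac{t^2}{n^2}K_m+O(q^{-3}).
\]
Here $J_m,K_m$ are evaluated at $(h_\flat,F_q)$, and $S_m=\re\big(\overline{\wh F_q(m)}\,\wh{a_\flat F_q}(m)\big)$. The same formula holds for $\wt h$. By \eqref{equal} the two quadratic polynomials in $t$ agree, up to $O(q^{-3})$, for $p=1,p_1,p_2$. Hence
\begin{equation}\label{coeff}
\wt J_m+\frac{\wt S_m}{n_*}=J_m+\frac{S_m}{n_*}+O(q^{-2}),\qquad \wt K_m=K_m+O(q^{-1}).
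\end{equation}
By \eqref{sharp} and \eqref{close}, replacing $(h_\flat,F_q)$ by $(h,F)$ and $(\wt h_\flat,\wt F_q)$ by $(\wt h,\wt F)$ changes $J_m,K_m,S_m$ by $o(1)$. So the conditions on $J_m$ and $K_m$ in the definition of matching hold for large $q$.

To treat $S$, we use \eqref{flux} and \eqref{close}:
\[
\Big|\sum_{|m|\le W}\wt J_m\Big|=\Big|\sum_{W<|m|\le2R}\wt J_m\Big|
\le\frac{C_0}q\Big(\sum_{|j|\ge W/2}\big|\wh{\wt\eta_\flat}(j)\big|+\frac Rq\Big)\le\frac{C_0}{qW}.
\]
The same bound holds for $\sum_{|m|\le W}J_m$. Multiply the first identity in \eqref{coeff} by $n_*$ and sum over $|m|\le W$. We get
\[
|S(\wt h,\wt F)-S(h,F)|\le C_0/W+o(1).
\]
If $W>2C_0/\tau$, this is less than $\tau$ for large $q$. Then $\wt h$ $(F,\tau)$--matches $h$, contrary to its choice.
\end{proof}

\section{Epilogue: proof of the Main Theorem}\label{epi}

\subsection{Reconstruction of the domain}

Write the $k$th Fourier coefficient of $\dot\eta$ as $r_ke^{i\theta_k}$, with $r_k\ge0$. We call $h$ \emph{nonresonant} if $r_k>0$ for all $k\ge1$, and no nontrivial finite integer combination of $\theta_1,\theta_2,\dots$ lies in $\pi\Z$.

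\begin{Lemma}\label{nonres}
Nonresonant domains form a residual subset of $\D$.
\end{Lemma}

The proof is in Section \ref{pnonres}.

\begin{proof}[\bf Proof of Theorem \ref{echo}]
Let $h$ be nonresonant and as in Theorem \ref{match}, and let $\wt h$ echo $h$. Every congruent copy of $\wt h$ also echoes $h$, so it $(F,0)$--matches $h$ for all $F$.

For $F=1$ we have $K_k=r_k^2/k^2$ when $k\ge1$. Thus $\wt r_k=r_k$. For $k>l\ge1$ take
\[
F_{k,l}=1+e^{i\theta_l}e^{ilx}+e^{i\theta_k}e^{ikx}.
\]
In general
\[
J_m(h,F)=\sum_{j\ne m}\frac1{m-j}\re\Big(\overline{\wh F(m)}\,\wh F(j)\,\wh{\dot\eta}(m-j)\Big).
\]
So $J_0(h,F_{k,l})=-r_l/l-r_k/k$, the least value compatible with the moduli. This forces the phases: up to a constant factor of modulus one,
\begin{equation}\label{forced}
\wt F_{k,l}=1+e^{i\wt\theta_l}e^{ilx}+e^{i\wt\theta_k}e^{ikx}.
\end{equation}
The equality of the values of $J_k$ then reads
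\begin{equation}\label{cos}
\cos(\wt\theta_k-\wt\theta_l-\wt\theta_{k-l})=\cos(\theta_k-\theta_l-\theta_{k-l}).
\end{equation}

Put $\vartheta_k=\theta_k-k\theta_1$ and $\wt\vartheta_k=\wt\theta_k-k\wt\theta_1$, modulo $2\pi$. They satisfy \eqref{cos} too, and $\vartheta_1=\wt\vartheta_1=0$. They are invariant under rotations of the domain and change sign under reflections. The case $k=2$ gives $\wt\vartheta_2=\pm\vartheta_2$. After an isometry we may thus assume $\wt\vartheta_2=\vartheta_2$ and $\wt\theta_1=\theta_1$.

The case $k=3$ gives $\wt\vartheta_3=\vartheta_3$ or $\wt\vartheta_3=2\vartheta_2-\vartheta_3$. In the latter case, $k=4$ with $l=1,2$ would give
\[
2\vartheta_2-\vartheta_3\pm(\vartheta_4-\vartheta_3)=2\vartheta_2\pm(\vartheta_4-2\vartheta_2)
\]
for some choice of the two signs. This relation involves $\vartheta_2$ nontrivially, which is impossible.

Let $k\ge4$, and assume $\wt\vartheta_j=\vartheta_j$ for $j<k$. If $\wt\vartheta_k\ne\vartheta_k$, the cases $l=1,2$ give $\wt\vartheta_k+\vartheta_k=2\vartheta_{k-1}=2\vartheta_{k-2}+2\vartheta_2$, again impossible. Hence $\wt\eta=\eta$.

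Now \eqref{forced} shows that $|\wt F|=|F|$ for $F=F_{k,l}$. The same argument applies to $F=1+e^{i\theta_k}e^{ikx}$ and to $F=1$. For all these $F$, the equality of the values of $S$ says that $g=a-\wt a$ is orthogonal to $|F|^2$. Using in turn $1$, $1+e^{i\theta_k}e^{ikx}$ and $F_{k+1,1}$, we find for $k\ge1$
\[
\wh g(0)=0,\qquad\re\big(\wh g(k)e^{-i\theta_k}\big)=0,\qquad\re\big(\wh g(k)e^{-i(\theta_{k+1}-\theta_1)}\big)=0 .
\]
Since $\theta_{k+1}-\theta_1-\theta_k\notin\pi\Z$, we get $g=0$.

By \eqref{mu2}, $\mu^2-\wt\mu^2$ is constant. Both $\mu$ and $\wt\mu$ are positive with mean $1$, so they coincide. As $\wt I_0=I_0$, we conclude that $\wt\rho=\rho$.
\end{proof}

\subsection{From spectra to echoes}

\begin{Lemma}\label{lambda}
Assume $\wt L=L$. Assume also that, for all $n$ outside a set of density zero, some $(1,n)$--length of $h$ belongs to $\Len(\wt h)$. Then $\wt I_0\ge I_0$.
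\end{Lemma}
\begin{proof}
By \eqref{two} and \eqref{sard}, for a set of $n$ of density one this length is a $(1,n')$--length of $\wt h$ with $n'>n_0$. Then \eqref{two} gives $n'=\lambda n+O(1/n)$, where $\lambda=(\wt I_0/I_0)^{3/2}$. This holds for infinitely many pairs of consecutive integers $n$. So $\lambda$ is a positive integer.
\end{proof}

For the Laplacian we use the following known facts. Let $\mathcal S(h)$ be the singular support in $(0,\infty)$ of the wave trace $\sum_j\cos(t\sqrt{\lambda_j})$, where the $\lambda_j$ are the Dirichlet eigenvalues.
\begin{itemize}
\item[\bf(W1)] The eigenvalues determine $L$ \cite{McS}, and $\mathcal S(h)\subset\Len(h)\cup L\N$ for all $h\in\D$ \cite{AM}.
\item[\bf(W2)] For $h$ in a residual subset of $\D$, $\Len(h)\subset\mathcal S(h)$, see \cite{GM} and \cite[Chapter 7]{PS}.
\item[\bf(W3)] Let $h\in\D$ and let $n$ be large. Suppose that the convex hull of the $(1,n)$--lengths has a neighbourhood containing no length of another periodic orbit, reversed orbits being identified. Then it meets $\mathcal S(h)$.
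\end{itemize}
The last fact comes from the Marvizi--Melrose parametrix \cite[Section 6]{MM}, see also \cite{HZ}. The noncoincidence condition of \cite{MM} serves to provide the isolation which is assumed here.

\begin{proof}[\bf Proof of the Main Theorem]
Let $\mathcal G$ be the intersection of the residual sets in Theorem \ref{echo} and (W2). We show in each case that $\wt h$ echoes $h$.

\smallskip\noindent{\bf(a)} The numbers $T_{p,n}$ coincide. By \eqref{two}, so do $L$ and $I_0$.

\smallskip\noindent{\bf(b)} The numbers $T_{1,n}(h)$ tend to $L$ and are lengths of orbits of $\wt h$. Estimate \eqref{sard} holds with any fixed number in place of $n_0$, and with $s$ arbitrary. Together with \eqref{two}, it shows that these orbits have an unbounded number of reflections. By Lemma \ref{graze} and \eqref{two}, $L\in\wt L\N$. By symmetry $L=\wt L$. Lemma \ref{lambda}, used in both directions, gives $\wt I_0=I_0$.

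\smallskip\noindent{\bf(c)} By (W1) and (W2), $\wt L=L$ and
\[
\Len(h)\subset\mathcal S(h)=\mathcal S(\wt h)\subset\Len(\wt h)\cup L\N .
\]
Lemma \ref{lambda} gives $\wt I_0\ge I_0$. By \eqref{two} and \eqref{sard}, $\wt h$ satisfies the hypothesis of (W3) for a set of $n$ of density one. For these $n$, (W3) and (W1) show that some $(1,n)$--length of $\wt h$ lies in $\mathcal S(h)$, and hence in $\Len(h)$. Lemma \ref{lambda} with the roles exchanged gives $I_0\ge\wt I_0$.
\end{proof}

\section{Some proofs}\label{proofs}

\subsection{Proof of Proposition \ref{coercive}}\label{pcoercive}

Integrating by parts, we may assume that no factor in the integrand of $I_k$ has order above $k$. Consider a monomial whose differentiated factors have orders $j_1,\dots,j_l\ge1$. The Gagliardo--Nirenberg inequalities for the bounded function $\rho'$, with H\"older's inequality, bound its integral by
\[
C(1+\|\rho\|_{H^k})^\nu,\qquad\nu=\frac{\sum_i(j_i-1)}{k-1}.
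\]
We have $\nu<2$ unless $l=2$ and $j_1=j_2=k$. By homogeneity, for some $\nu<2$ and a universal constant $c_k$,
\[
I_k=c_k\int_\T\rho^{-(2k+5)/3}(\rho^{(k)})^2+O\big((1+\|\rho\|_{H^k})^\nu\big).
\]
It remains to show that $c_k\ne0$.

Take $\rho=1+2t\cos m\f$ with $m\ge2$, so that $h=1+2t'\cos m\f$ with $t'=t/(1-m^2)$. Each $I_j$ has no term linear in $t$. Its $t^2$ coefficient is a polynomial in $m$ of degree at most $2j$, and for $j=k$ the coefficient of $m^{2k}$ is $4\pi c_k$. Express $L-\mathbf D$ as a formal series in $\omega=2\pi/\mathbf N$. By \eqref{Ik}, its $t^2\omega^{2k+2}$ coefficient is a fixed linear combination of these polynomials with $j\le k$. So it suffices to show that this coefficient has degree $2k$ in $m$.

By construction, $\frac\omega{2\pi}(L-\mathbf D)$ is the formal critical value, with respect to $U$, of the mean of $2h(\Psi)\sin\Delta$. To first order in $t$, the critical point is $U=x+b\sin mx$. Then
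\[
\Psi=x+b\cos\tfrac{m\omega}2\sin mx,\qquad\Delta=\tfrac\omega2+b\sin\tfrac{m\omega}2\cos mx .
\]
The part of the mean which is quadratic in $(b,t')$ equals
\[
-\tfrac12b^2\sin\tfrac\omega2\sin^2\tfrac{m\omega}2
+2bt'\big(\cos\tfrac\omega2\sin\tfrac{m\omega}2-m\sin\tfrac\omega2\cos\tfrac{m\omega}2\big).
\]
Its critical value in $b$ is
\[
\frac{2t^2\sin\frac\omega2}{(m^2-1)^2}\Big(\cot\frac\omega2-m\cot\frac{m\omega}2\Big)^2 .
\]
The bracket equals $\sum_{j\ge1}e_j(m^{2j}-1)\omega^{2j-1}$ with all $e_j>0$. Hence the coefficient of $t^2\omega^{2k+3}$ has degree exactly $2k$ in $m$. \qed

\subsection{Proof of Lemma \ref{second}}\label{psecond}

We drop the subscript $\flat$. By \eqref{tame}, $\|z_k\|_{C^{s-4}}\le CN^{(2k-4)_+}$. Since $\eps N\le1$, we have $z/\eps=z_0+\eps^2z_1+O(\eps^4)$ in $C^{s-4}$. The Taylor expansions below therefore hold in $C^{s-20}$, and we only need their coefficients.

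We have $D(\psi-\delta,\psi+\delta)=\rho(\psi)\delta^3/3+(\rho''-\rho)(\psi)\delta^5/60+\cdots$. For the points $\Phi^{\pm1/2}\f$, we have $\psi=\f+zz'/8+\cdots$ and $\delta=z/2+z(zz')'/48+\cdots$. Thus
\[
\int\Lambda_1=\int\Big(\frac{\rho'z^3z'+\rho z^2(zz')'}{192}+\frac{(\rho''-\rho)z^4}{1920}\Big)
=\int\Big(-\frac{\rho z^2z'^2}{96}+\frac{(\rho''-\rho)z^4}{1920}\Big),
\]
and
\[
12(\mathbf H_0+\mathbf H_1)=\rho z^3\Big(1+\frac{(\rho zz')'}{4\rho}+\frac{(\rho''-\rho)z^2}{40\rho}\Big).
\]
To leading order $z=\omega\mu$. Moreover $\partial_\f=\mu^{-1}\partial_x$, and $\rho$ is proportional to $\mu^{-3}$. So the last bracket is $1+\omega^2\Theta+O(\omega^4)$, where
\[
\Theta=\frac14\Big(\frac{\ddot\mu}\mu-\frac{3\dot\mu^2}{\mu^2}\Big)+\frac1{40}\Big(-\frac{3\ddot\mu}\mu+\frac{15\dot\mu^2}{\mu^2}-\mu^2\Big)
=\frac{7\ddot\mu}{40\mu}-\frac{3\dot\mu^2}{8\mu^2}-\frac{\mu^2}{40}.
\]
It follows that $z=\eps\rho^{-1/3}(1-\omega^2\Theta/3+O(\omega^4))$. Hence $X\circ U=x+\omega^2\xi+O(\omega^4)$, where $\xi$ has zero mean and $\dot\xi=-\Theta/3+\text{const}$.

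Next, $\Psi=U+\omega^2U''/8+O(\omega^4)$. So the coefficient of $\omega^2$ in $X\circ\Psi$ is $\xi+\dot\mu/(8\mu)$. It has zero mean, and its derivative is $\ddot\mu/(15\mu)+\mu^2/120+\text{const}$. By \eqref{etaa} it equals $\eta$.

Finally, $2\sin\Delta=\omega U'+\omega^3(U'''-U'^3)/24+O(\omega^5)$. Dividing by $\omega\Psi'$ gives $1+\omega^2a+O(\omega^4)$. \qed

\subsection{Proof of Lemma \ref{nonres}}\label{pnonres}

Let $\Pi_k:\D\to\mathbb C^k$ send $h$ to the Fourier coefficients of $\dot\eta$ with indices $1,\dots,k$. This map is continuous. The domains which fail to be nonresonant form a countable union of sets $\Pi_k^{-1}(Z)$, with $Z$ closed and nowhere dense. So it suffices to prove that the differential of $\Pi_k$ is onto at a dense set of points. We do so at nowhere analytic $h$, which are dense in $C^\infty(\T)$.

Suppose the differential at $h$ is not onto. Then there is a real trigonometric polynomial $g\ne0$, with zero mean, such that $\int g\,(\ddot\mu/\mu+\mu^2/8)\,dx$ is stationary at $h$. The only constraints on $\mu$ are $\int\mu=2\pi$ and the closing condition $\int e^{iu}\mu^{-2}dx=0$. Hence there are $\lambda_0\in\R$ and $\lambda_1\in\mathbb C$ with
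\[
\frac{d^2}{dx^2}\Big(\frac g\mu\Big)-\frac{g\ddot\mu}{\mu^2}+\frac{g\mu}4
=\lambda_0+\re\Big(\lambda_1\big(iv-2e^{iu}\mu^{-3}\big)\Big),\qquad v(x):=\int_x^{2\pi}e^{iu}\mu^{-2}.
\]
The coefficient of $\ddot\mu$ is $-2g/\mu^2$. On an interval where $g\ne0$, the functions $(u,\mu,\dot\mu,v)$ thus solve an analytic system of ordinary differential equations. So $\rho$, and with it $h$, is analytic on an interval. \qed

\end{document}
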